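\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}
\def\Aut{\operatorname{Aut}}
\def\dv{\operatorname{div}}
\def\diam{\operatorname{diam}}
\def\vol{\operatorname{vol}}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\DD{\mathbb D}
\def\eps{\varepsilon}
\let\phi=\varphi

\begin{document}
\title[The Greene--Krantz conjecture and extremal bases]{The Greene--Krantz conjecture for domains with extremal bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Greene--Krantz conjecture for smoothly bounded $\CC$-convex domains. More generally, we prove it for smoothly bounded pseudoconvex domains with vanishing first Betti number which have extremal bases near their points of infinite type.
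\end{abstract}

\maketitle

\section{Introduction}

Extremal bases allow one to read off the invariant metrics of a domain from its shape. On a $\CC$-convex domain without complex lines, the minimal basis determines the Kobayashi metric up to constants depending only on the dimension \cite{NPZ}. N.~Nikolov, P.~Pflug and P.~J.~Thomas \cite{NPT} compared the different bases in use and localized this estimate.

A main use of such estimates is the study of domains with non-compact automorphism group. After the ball theorem of B.~Wong \cite{Won} and J.-P.~Rosay \cite{Ros}, E.~Bedford and S.~Pinchuk \cite{BP} classified the smoothly bounded convex domains of finite type with non-compact group. H.~Gaussier \cite{Gau} obtained a local result by scaling along extremal bases. In these theorems finite type is a hypothesis. R.~E.~Greene and S.~G.~Krantz \cite{GK} conjectured that it is a consequence: \emph{if $D\subset\CC^n$ is a bounded pseudoconvex domain with $\mathcal C^\infty$-smooth boundary, then every boundary point at which an orbit of $\Aut(D)$ accumulates is of finite type in the sense of D'Angelo.}

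In $\CC^2$, exponentially flat accumulation points were excluded in \cite{KK}, and convex domains are the subject of \cite{Kra}. In higher dimensions the closest work is due to A.~Zimmer \cite{Zim}. He proved the conjecture for convex domains in two cases: when the accumulation points meet two different closed complex faces, and when the inner normal stays at bounded Kobayashi distance from an orbit (see also \cite{Noa}). So both convexity and information on the approach of the orbits were needed. Here we assume nothing about the orbits, and nothing about the boundary near its points of finite type. Near the remaining points we replace convexity by the existence of extremal bases.

Let $\kappa_D$ and $k_D$ be the Kobayashi metric and distance. We use two notions for a point $a\in\partial D$.

(a) \textit{Extremal bases.} The domain $D$ has extremal bases near $a$ if there are holomorphic coordinates near $a$ and a number $c\in(0,1]$ such that every $y\in D$ close to $a$ carries a Hermitian norm $\|\cdot\|_y$ with
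$$
E_y:=\{y+v:\|v\|_y<1\}\subset D,\qquad \kappa_D(y;v)\ge c\|v\|_y .
$$
The basis is formed by the axes of the ellipsoid $E_y$. Note that $\kappa_D(y;v)\le\|v\|_y$. Since $D$ is bounded, we may add a large multiple of $|v|^2$ to $\|v\|_y^2$. So we always assume that $E_y$ is small.

(b) \textit{$\CC$-convexifiability.} The domain $D$ is $\CC$-convexifiable near $a$ if, in some holomorphic coordinates, it coincides near $a$ with a bounded $\CC$-convex domain $G$. By \cite[Proposition 3.3]{NPT}, it suffices that in these coordinates the complex tangent hyperplanes at the boundary points near $a$ locally miss $D$.

Property (b) implies (a). Indeed, let $e_j(y)$ be a minimal basis of $G$ at $y$, with radii $s_j(y)$. By \cite{NPZ}, the three quantities
$$
\kappa_G(y;v),\qquad \sum_{j=1}^n\frac{|\langle v,e_j(y)\rangle|}{s_j(y)},\qquad \frac1{\sup\{t>0:y+t\DD v\subset G\}}
$$
are comparable. Moreover, $\kappa_D$ and $\kappa_G$ are comparable near $a$ (cf.~\cite{JP}).

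\begin{Theorem}\label{main}
Let $D\subset\CC^n$ be a bounded pseudoconvex domain with $\mathcal C^\infty$-smooth boundary which has extremal bases near each point of infinite type. Assume that $H^1(D,\RR)=0$, or that $\partial D$ contains no non-constant analytic disc. Then every orbit accumulation point is of finite type.

If, in addition, $D$ has extremal bases near some orbit accumulation point, then all boundary points are of finite type.
\end{Theorem}

Since $\CC$-convex domains are pseudoconvex and contractible (cf.~\cite{APS}), we get the following.

\begin{Corollary}
Let $D$ be a bounded domain with $\mathcal C^\infty$-smooth boundary and non-compact automorphism group. If $D$ is $\CC$-convex, or more generally simply connected and $\CC$-convexifiable near every boundary point, then $D$ is of finite type.
\end{Corollary}

The conjecture for arbitrary pseudoconvex domains is not settled here. The remark at the end says where the hypotheses enter.

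In Section 2 we obtain a one-parameter group of automorphisms by scaling, in the spirit of \cite{Fra,Kim}. As in \cite{BP}, we then study its generator $X$ at the boundary. Global regularity of the Bergman projection is not assumed. Instead, Section 3 shows directly that $X$ is smooth on $\overline D$, using a large weight as in \cite{Koh}, but with the opposite sign. In Section 4 we find the $2$-jet of $X$ along its zero set. The decisive step is in Section 5. A small perturbation of $iX$ generates self-maps with an interior fixed point, and the Cauchy estimates at that point force the $2$-jet to be non-degenerate.

\section{A vector field obtained by scaling}

From now on $D$ is bounded, pseudoconvex and $\mathcal C^\infty$-smooth, $r$ is a smooth defining function, $\delta:=-r$, and $o\in D$. We write $f\lesssim g$ if $f\le Cg$, and $f\sim g$ if $f\lesssim g\lesssim f$. Vector fields are regarded as maps into $\CC^n$. Boundedness and the existence of inner balls give
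\begin{equation}\label{triv}
|v|\lesssim\kappa_D(y;v)\lesssim\frac{|\partial r_y(v)|}{\delta(y)}+\frac{|v|}{\sqrt{\delta(y)}},\qquad k_D(o,y)\lesssim1+|\log\delta(y)|.
\end{equation}
We shall also use the following known facts.

$\bullet$ $D$ is taut \cite{KR}, so $\kappa_D$ is continuous.

$\bullet$ There is a function $\varrho\in\mathcal C(\overline D)$ which is negative and plurisubharmonic in $D$ and vanishes on $\partial D$ \cite{DF}.

$\bullet$ The points of finite type form an open subset of $\partial D$ \cite{DA}. Near such a point, $\kappa_D(y;v)\gtrsim|v|\delta(y)^{-\sigma}$ for some $\sigma>0$ \cite{Cho}.

$\bullet$ Finitely many functions in $A^\infty:=\mathcal O(D)\cap\mathcal C^\infty(\overline D)$ without a common zero in $\overline D$ generate the unit ideal \cite{HS,Koh}.

\begin{Lemma}\label{slow}
Let $D$ have extremal bases near $a$, and put $E_y':=\{y+v:\|v\|_y<c/4\}$. Then, for $y$ close to $a$ and $y'\in E_y'$,
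$$
\kappa_D(y';v)\sim\|v\|_y,\qquad\delta(y')\sim\delta(y).
$$
In particular, $E_y'$ contains a Kobayashi ball about $y$ whose radius does not depend on $y$. Moreover, $\kappa_D(y;v)\sim1/\delta(y)$ if $|v|\sim|\partial r_y(v)|\sim1$.
\end{Lemma}

\begin{proof}
If $\|y'-y\|_y\le1/2$, then $c\|v\|_{y'}\le\kappa_D(y';v)\le2\|v\|_y$. For $y'\in E_y'$ this gives $\|y-y'\|_{y'}\le1/2$, so we may interchange $y$ and $y'$. This proves the first relation. A complex line through $y$ in a transversal direction $v$ leaves $D$, hence $E_y$, within distance $O(\delta(y))$. With \eqref{triv} this gives the last assertion. It also gives $1/\delta(y)\sim\max_{|v|=1}\|v\|_y$, whence $\delta(y')\sim\delta(y)$.
\end{proof}

\begin{Proposition}\label{field}
Let $\psi_k\in\Aut(D)$ converge locally uniformly to a map $\pi:D\to\partial D$. Assume that $D$ has extremal bases near each point of a compact set containing $\pi(D)$, and that $\pi$ is constant or $H^1(D,\RR)=0$. Then there is a holomorphic vector field $X$ on $D$, without zeros, with the following properties, where $h(y):=\kappa_D(y;X(y))$.

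{\rm(i)} $h(y)\le Ce^{Ck_D(y,y')}h(y')$ for all $y,y'\in D$.

{\rm(ii)} The integral curve $\zeta\mapsto\phi_\zeta(y)$ of $X$ is defined on a half-plane $\{\Imm\zeta>-\gamma(y)\}$. For the largest such $\gamma(y)$ one has $1/h\lesssim\gamma\le1/(2h)$.

{\rm(iii)} The function $-\gamma$ is plurisubharmonic.
\end{Proposition}

Thus $\phi_\zeta$ maps $D$ into itself for $\Imm\zeta\ge0$, and is an automorphism for $\zeta\in\RR$. Moreover, $\gamma\circ\phi_\zeta=\gamma+\Imm\zeta$, and $h\circ\phi_\zeta\le h$ for $\Imm\zeta\ge0$.

\begin{proof}
Apply Lemma \ref{slow} along the $\psi_k$-image of a path from $y$ to $y'$. For large $k$ this gives
\begin{equation}\label{har}
\delta(\psi_k(y))\le Ce^{Ck_D(y,y')}\delta(\psi_k(y')).
\end{equation}
Put $\delta_k:=\delta(\psi_k(o))$. By \eqref{triv} and \eqref{har}, the holomorphic matrix functions $M_k:=\delta_k(d\psi_k)^{-1}$ are locally bounded. So we may assume that $M_k\to M$. By \eqref{triv} again, $M(y)v=0$ whenever $\partial r_{\pi(y)}(v)=0$.

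Let $\nu$ be a smooth vector field near $\partial D$ with $\partial r(\nu)=1$. The fields $V_k:=iM_k(\nu\circ\psi_k)$ are the pull-backs of $i\delta_k\nu$, and they converge to $V:=iM(\nu\circ\pi)$. By Lemma \ref{slow},
\begin{equation}\label{len}
\kappa_D(y;V_k(y))\sim\delta_k/\delta(\psi_k(y)).
\end{equation}
So $V$ has no zeros. Also $d\pi(V)=\lim i\delta_k\,\nu\circ\psi_k=0$.

Since $M$ is holomorphic and annihilates complex tangent vectors,
$$
\bar\partial V=\alpha\otimes V,\qquad \alpha:=\partial r\big(\bar\partial(\nu\circ\pi)\big)=-\sum_{j,l}(r_{j\bar l}\,\nu_j)\circ\pi\ d\overline{\pi_l}.
$$
Up to sign, $\alpha+\overline\alpha$ is the pull-back by $\pi$ of the D'Angelo form of $\partial D$. The differential of the D'Angelo form vanishes on the null space of the Levi form \cite{BS}, and $d\pi$ takes values in this space. Hence $\alpha+\overline\alpha$ is closed. By our assumption it equals $d\theta$ for a real function $\theta$. Then $X:=e^{-\theta}V$ is holomorphic. We have $|d\theta(v)|\lesssim|d\pi(v)|\lesssim\kappa_D(y;v)$, so (i) follows from \eqref{har} and \eqref{len}.

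To prove (ii), follow the real trajectory of $i\zeta\delta_k\nu$ from $\psi_k(y)$ for unit time. Along it $\delta$ changes at the constant rate $2\delta_k\Imm\zeta$. If $\Imm\zeta>-\delta(\psi_k(y))/(4\delta_k)$, then $\delta\ge\delta(\psi_k(y))/2$ on the trajectory. It is therefore covered by a chain of Euclidean balls whose doubles lie in $D$, and the number of balls is bounded independently of $k$. Apply $\psi_k^{-1}$ to these balls. By tautness, the trajectory of $\zeta V_k$ from $y$ stays in a fixed compact subset of $D$. So the trajectory of $\zeta V$ exists for unit time. The function $\theta$ is constant along it, because $d\pi(V)=0$. In view of \eqref{len}, we get $\gamma\gtrsim1/h$. The bound $\gamma\le1/(2h)$ is the Schwarz lemma.

Finally, $(y,\zeta)\mapsto\phi_\zeta(y)$ is holomorphic on the open set $\mathcal D:=\{(y,\zeta):\Imm\zeta>-\gamma(y)\}$. Suppose that points $(y_j,\zeta_j)\in\mathcal D$ tend to $(y,\zeta)\in D\times\CC$ with $\Imm\zeta<0$, and that $\phi_{\zeta_j}(y_j)\to y'\in D$. Then $y=\phi_{-\zeta}(y')$, so $(y,\zeta)\in\mathcal D$. Hence
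$$
-1/\varrho(\phi_\zeta(y))-1/\varrho(y)+|\zeta|^2
$$
is a plurisubharmonic exhaustion of $\mathcal D$. It follows that $-\log(\gamma(y)+\Imm\zeta)$ is plurisubharmonic. Now (iii) holds because $-s\log(1+\gamma/s)$ decreases to $-\gamma$ as $s\to\infty$.
\end{proof}

\section{Boundary regularity}

By (i) and \eqref{triv}, $|X|\lesssim\delta^{-N}$ for some $N$. Functions with such a bound will be called tempered. Recall that a tempered holomorphic function $F$ has a distribution boundary value. In particular, $\lim_{\tau\to0}\int_{\{\delta>\tau\}}F\chi$ exists for every $\chi\in\mathcal C^\infty(\overline D)$, and it is continuous with respect to the norm $\sup\delta^N|F|$ (cf.~\cite{Str}). We write $\dv X:=\sum_j\partial X_j/\partial y_j$.

\begin{Proposition}\label{smooth}
A tempered holomorphic vector field $X$ which generates a one-parameter group $(\phi_t)\subset\Aut(D)$ is $\mathcal C^\infty$-smooth on $\overline D$.
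\end{Proposition}

\begin{proof}
\emph{Step 1. The boundary value of $\Ree\partial r(X)$ is zero.} The operators $U_tf:=(f\circ\phi_t)\det d\phi_t$ are unitary on the Bergman space, and $\partial_tU_tf=\dv((U_tf)X)$. So $U_tf$ and its first two $t$-derivatives are uniformly tempered. For holomorphic polynomials $f,g$ we may therefore differentiate the identity $\langle U_tf,g\rangle=\langle f,U_{-t}g\rangle$ at $t=0$. This gives
$$
0=\lim_{\tau\to0}\int_{\{\delta>\tau\}}\big(\dv(fX)\overline g+f\,\overline{\dv(gX)}\big)
=\lim_{\tau\to0}\int_{\{\delta=\tau\}}2f\overline g\,\Ree\partial r(X)\frac{d\sigma}{|\nabla r|}.
$$
The products $f\overline g$ span a dense subspace of $\mathcal C^\infty(\partial D)$, which proves the claim.

\emph{Step 2. If $\partial^\mu$ is a holomorphic derivative of order $s\ge1$, then}
\begin{equation}\label{point}
|\partial r(\partial^\mu X)|\le C_s\Big(\delta|\nabla^sX|+\sum_{j<s}|\nabla^jX|+1\Big).
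\end{equation}
It suffices to prove this near a point $b\in\partial D$. By polarization, we may take $\partial^\mu=\partial_w^s$, where $(z,w)$ are linear coordinates and $\partial_w$ is transversal to $\partial D$ at $b$. By Borel's lemma there are smooth functions $c_j$ such that $c_j=\partial r/\partial y_j$ on $\partial D$ and $\partial c_j/\partial\overline w$ vanishes to infinite order on $\partial D$. Put $F:=\sum c_jX_j$. Then $\partial F/\partial\overline w$ is smooth up to the boundary.

On each line $\{z=\mathrm{const}\}$ the function $F$ has a distribution boundary value, which depends continuously on $z$. By Step 1, its real part is zero. So on this line $\Ree F$ solves a Dirichlet problem with smooth right-hand side and zero boundary data. Hence all derivatives of $\Ree F$ in $w$ and $\overline w$ are bounded near $b$, uniformly in $z$. Since $\partial_wF=2\partial_w\Ree F-\overline{\partial_{\overline w}F}$, the function $\partial_w^sF$ is bounded as well. Now \eqref{point} follows from the Leibniz rule and $c_j=\partial r/\partial y_j+O(\delta)$.

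\emph{Step 3.} Fix $s$, and choose $N$ such that $\delta^N\nabla^jX$ is bounded for $j\le s+1$. For $\eta,t>0$ put
$$
\omega:=\delta^2\Big(\frac{\delta}{\delta+\eta}\Big)^{2N},
$$
and let $\|\cdot\|$ be the $L^2$-norm on $D$ with weight $\omega e^{t|y|^2}$. Put $v:=\partial^\mu X$ and $F:=\dv v+t\sum\overline y_jv_j$. The integral of $\dv(\overline F\omega e^{t|y|^2}v)$ over $D$ vanishes. Since $v$ is holomorphic, $\partial\overline F(v)=t|v|^2$, and we obtain
$$
\|F\|^2+t\|v\|^2=-\int_D\overline F\,\partial\omega(v)\,e^{t|y|^2}\le(2N+2)\|F\|\,\|\partial r(v)/\delta\|.
$$
Thus $\sqrt t\,\|v\|\le(N+1)\|\partial r(v)/\delta\|$. By \eqref{point},
$$
\sqrt t\,\|\nabla^sX\|\le C\Big(\|\nabla^sX\|+\sum_{j<s}\|\nabla^jX/\delta\|\Big)+C_t .
$$
Here and below $C$ does not depend on $t$ or $\eta$, and $C_t$ does not depend on $\eta$.

The quotient $\omega/\delta^2$ is an increasing function of $\delta$. So Hardy's inequality holds with the weight $\omega$ along normal segments of length about $1/t$. On such segments $e^{t|y|^2}$ varies by a bounded factor. This gives $\|\nabla^jX/\delta\|\le C\|\nabla^{j+1}X\|+C_t$ for $j<s$. Consequently $\sqrt t\,\|\nabla^sX\|\le C\|\nabla^sX\|+C_t$.

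Fix a large $t$. Then $\|\nabla^sX\|$, and hence $\|\nabla^{s-1}X/\delta\|$, is bounded independently of $\eta$. Letting $\eta\to0$, we get $\nabla^{s-1}X\in L^2(D)$. Since $s$ is arbitrary, the proof is complete.
\end{proof}

\section{The zeros of the vector field}

Let $X$ be given by Proposition \ref{field}, and extend it smoothly to $\CC^n$ with compact support. Its Taylor series at boundary points are holomorphic, and its derivatives are holomorphic along analytic discs in $\overline D$. The maps $\phi_\zeta$, $\Imm\zeta\ge0$, extend to smooth self-maps of $\overline D$. So $X$ is tangent to $\partial D$, and $iX$ nowhere points outward.

Let $Z\subset\partial D$ be the zero set of $X$ in $\overline D$. On $\phi_{is}(D)$ we have $|X|\lesssim h\le1/(2s)$. Therefore
\begin{equation}\label{att}
Z=\bigcap_{s>0}\phi_{is}(\overline D).
\end{equation}
This is a decreasing intersection, so $Z$ is non-empty, compact and connected.

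Holomorphic coordinates $(z,w)\in\CC^{n-1}\times\CC$ will be called \emph{normalized} at $b\in\partial D$ if $b=0$ and $dr(0)$ is a negative multiple of $d\Imm w$. This can always be achieved by an affine change. We then put
$$
e:=(0,1),\qquad y_\eps:=(0,i\eps),
$$
and denote by $v^w$ the last component of a vector $v$.

\begin{Lemma}\label{rough}
If $b\in Z$, then $\eps\lesssim h(y_\eps)\lesssim\sqrt\eps$ as $\eps\to0$.
\end{Lemma}

\begin{proof}
The differential $d\phi_\zeta(b)$ maps the half-space $\{\Imm w>0\}$ into its closure. So its last component is $a(\zeta)w$ with $a(\zeta)\ge0$. The function $a$ is holomorphic for $\Imm\zeta>0$ and $a(0)=1$, so $a\equiv1$. Thus $X^w$ has no linear term, and the upper bound follows from \eqref{triv}.

For a small $\rho>0$, the function $\gamma$ is positive and superharmonic on the disc $\{z=0,\ |w-i\rho|<\rho\}\subset D$. By (i) and (ii), $\gamma\gtrsim\gamma(y_\eps)$ on $\{z=0,\ |w-i\eps|\le\eps/2\}$. Comparison with the Green function with pole at $i\eps$ gives $\gamma(y_\rho)\gtrsim\eps\gamma(y_\eps)$. This is the lower bound.
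\end{proof}

Call $p\in Z$ \emph{rigid} if no non-constant analytic disc in $Z$ passes through $p$. Let $f\in\mathcal C(Z)$ be subharmonic along all analytic discs in $Z$. For $\eta>0$, every maximum point of $f(y)+\eta|y|^2$ on $Z$ is rigid. Hence
\begin{equation}\label{max}
\max_Zf=\sup\{f(p):p\text{ is rigid}\}.
\end{equation}

\emph{For the rest of this section we assume that $D$ has extremal bases near every point of $Z$.} Near a point of $Z$ we use the coordinates from (a), normalized at that point. We write $\|\cdot\|:=\|\cdot\|_{y_\eps}$. By \eqref{triv}, $\|v\|\lesssim|v|/\eps$ for all $v$, and $\|v\|\lesssim|v|/\sqrt\eps$ if $v^w=0$. Let $B_R$ be the Kobayashi ball of radius $R$ about $y_\eps$.

\begin{Lemma}\label{trans}
Let $p\in Z$ be rigid, and fix $R$ and $K$.

{\rm(1)} The sets $E_{y_\eps}$ and $B_R$ shrink to $p$ as $\eps\to0$. On $B_R$ we have $\kappa_D\sim\|\cdot\|$ and $\delta\sim\eps$, with constants depending on $R$.

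{\rm(2)} Let $y\in B_R$, $|x|\le K\eps$ and $\Imm x^w\ge-o(\eps)$. Then, for small $\eps$, the point $y+x$ lies in $B_{R'}$ with $R'=R'(R,K)$, and
$$
\kappa_D(y+x;\cdot)\le C_0\,\kappa_D(y;\cdot),
$$
where $C_0$ does not depend on $R$ or $K$.
\end{Lemma}

\begin{proof}
On $E'_{y_\eps}$ we have $|X|\lesssim h\lesssim\sqrt\eps$. If these ellipsoids did not shrink, they would accumulate on a disc in $Z$ centered at $p$. So they shrink, and the rest of (1) follows by iterating Lemma \ref{slow}.

To prove (2), note that $\delta\sim\delta(y)\sim\eps$ on $E_y'$ and that $E'_y$ shrinks to $p$. So $r(y'+sx)\le r(y')+o(\eps)$ for $y'\in E_y'$ and $s\in[0,1]$. It follows that $E_y'+x\subset D$, which gives the inequality with $C_0=4/c^2$. It also follows that the segment $[y,y+x]$ has bounded Kobayashi length.
\end{proof}

\begin{Lemma}\label{jet}
Let $p\in Z$ be rigid. Then $dX(p)=0$, and $d^2X(p)(v,v')=0$ if $v$ and $v'$ are complex tangent vectors.
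\end{Lemma}

\begin{proof}
Put $h_\eps:=h(y_\eps)$. The main point is that $h_\eps\lesssim\eps$. Suppose, on the contrary, that $h_\eps/\eps\to\infty$ along a sequence. For $K\ge1$ consider the vector fields
$$
\Theta:=\frac{\eps}{h_\eps}\,\frac{\partial X}{\partial w},\qquad\Theta_\pm(y):=\frac{X(y\pm K\eps e)}{Kh_\eps}.
$$
Since $X(y_\eps)=i\eps\,\partial_wX(y_\eps)+O(\eps^2)$, we have $\|\Theta(y_\eps)\|\sim1$. By Taylor's formula,
$$
\Theta_\pm=\pm\Theta+\frac{X}{Kh_\eps}+O\Big(\frac{K\eps^2}{h_\eps}\Big).
$$
So (i) and Lemma \ref{trans} give, for fixed $R$ and $K$,
\begin{equation}\label{close}
\|\Theta_\pm\mp\Theta\|\le C_R/K+o(1)\quad\text{on }B_R.
\end{equation}
Taking $K=1$, we see that $\|\Theta\|$ is bounded on $B_R$ by a constant depending only on $R$. By the Cauchy estimates, the same holds for $d\Theta$.

The integral curve of $\Theta_\pm$ through $y_\eps$ is
$$
c_\pm(\zeta)=\phi_{\zeta/(Kh_\eps)}(y_\eps\pm K\eps e)\mp K\eps e,\qquad\Imm\zeta\ge0 .
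$$
Before the final translation, its Kobayashi speed is at most
$$
\frac{h(y_\eps\pm K\eps e)}{Kh_\eps}\le C_0\|\Theta_\pm(y_\eps)\|\lesssim1,
$$
with a constant independent of $K$. Fix $\Lambda>0$. By Lemma \ref{trans}(2), for $|\zeta|\le\Lambda$ and small $\eps$ the curve $c_\pm$ lies in $D$ and has speed at most $C_1$. Here $C_1$ depends on neither $K$ nor $\Lambda$. So $c_\pm(\zeta)\in B_{C_1\Lambda+1}$.

Now take $R:=C_1\Lambda+2$, then $K$ large, then $\eps$ small. We compare the trajectory of $\zeta\Theta$ with $c_+(\zeta)$ if $\Imm\zeta\ge0$, and with $c_-(-\zeta)$ otherwise. By \eqref{close} and Gronwall's lemma, the integral curve of $\Theta$ through $y_\eps$ exists in $D$ on the whole disc $\{|\zeta|\le\Lambda\}$. Hence $\kappa_D(y_\eps;\Theta(y_\eps))\le1/\Lambda$. For large $\Lambda$ this contradicts $\|\Theta(y_\eps)\|\sim1$.

Thus $h_\eps\lesssim\eps$, and so $\|X\|\lesssim\eps$ on $E'_{y_\eps}$. The Cauchy estimates give
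\begin{equation}\label{cauchy}
\|dX(y_\eps)v\|\lesssim\eps\|v\|,\qquad\|d^2X(y_\eps)(v,v')\|\lesssim\eps\|v\|\|v'\|.
\end{equation}
Since $E_{y_\eps}$ shrinks to $p$, we have $|\cdot|\le o(1)\|\cdot\|$. Letting $\eps\to0$ gives both assertions.
\end{proof}

By \eqref{max}, applied to $|dX|^2$, we get
\begin{equation}\label{dX}
dX=0\quad\text{on }Z.
\end{equation}
So at each $b\in Z$ the quadratic part $Q$ of $X$ is a tensor. Moreover, $h(y_\eps)\lesssim\eps$ and \eqref{cauchy} hold at every $b\in Z$.

Since $X$ is tangent to $\partial D$, the holomorphic quadratic form $Q^w$ is real on $\{\Imm w=0\}$. Hence $Q^w=\lambda w^2$ with $\lambda\in\RR$. We have $\lambda\ge0$, because $iX$ does not point outward. If $\lambda=0$, then \eqref{triv} gives $h(y_\eps)\lesssim\eps^{3/2}$, contrary to Lemma \ref{rough}. So $\lambda>0$. The covector $\xi_b:=\lambda\,dw$ does not depend on the normalized coordinates, is continuous in $b\in Z$, and satisfies
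\begin{equation}\label{xi}
\xi(Q(v))=\xi(v)^2 .
\end{equation}

At a rigid point we rescale $w$ so that $\lambda=1$. Then, by Lemma \ref{jet},
\begin{equation}\label{Q}
Q(z,w)=(wAz+w^2\beta,\ w^2)
\end{equation}
for a matrix $A$ and a vector $\beta$. The flow of $Q$ is
\begin{equation}\label{flow}
\Phi_\zeta(z,w)=\Big(\mu^Az+w\int_1^\mu(\mu/s)^A\beta\,ds,\ \mu w\Big),\qquad\mu:=\frac1{1-\zeta w}.
\end{equation}
Since $\eps^{-2}X(\eps x)\to Q(x)$ in $\mathcal C^1_{\rm loc}$, we have for fixed $\zeta$ with $\Imm\zeta\ge0$
\begin{equation}\label{lim}
\phi_{\zeta/\eps}(y_\eps)=\eps\Phi_\zeta(0,i)+o(\eps),\qquad d\phi_{\zeta/\eps}(y_\eps)\to d\Phi_\zeta(0,i).
\end{equation}
The points $\phi_{\zeta/\eps}(y_\eps)$ lie in $B_R$ for a fixed $R$, because $h(y_\eps)\lesssim\eps$.

\begin{Proposition}\label{V}
There is a vector field $V_0$ with coefficients in $A^\infty$ such that $\xi(V_0)=1$ on $Z$.
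\end{Proposition}

\begin{proof}
Put $u:=\dv X\in A^\infty$. For $b\in Z$, the number $du_b(v)$ is the trace of $d^2X(b)(v,\cdot)$. If $v$ is complex tangent at $b$, then by \eqref{cauchy} the trace of $d^2X(y_\eps)(v,\cdot)$ is $O(\sqrt\eps)$. Hence $du=g\xi$ on $Z$ for some $g\in\mathcal C(Z)$. We claim that $\Ree g\ge1$.

Where $g\ne0$, \eqref{xi} reads $du(Q(v))=du(v)^2/g$. So $g$ is holomorphic along any analytic disc in $Z$, off its zeros. By Rad\'o's theorem it is holomorphic along the whole disc. In view of \eqref{max}, it is enough to prove the claim at a rigid point.

At such a point $\dv Q=gw$, so $\det d\Phi_{is}(0,i)=(1+s)^{-g}$. Fix $s>0$ and put $y':=\phi_{is/\eps}(y_\eps)$. By \eqref{lim}, $\Imm(y')^w=\eps/(1+s)+o(\eps)$. The following estimates hold for small $\eps$, with constants independent of $s$. Since $\phi_{is/\eps}$ does not increase $\kappa_D$,
$$
(1+s)^{-2\Ree g}\vol E_{y_\eps}\lesssim\vol E_{y'}.
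$$
On the other hand, $\|\cdot\|_{y_\eps}\lesssim\|\cdot\|_{y'}$ by Lemma \ref{trans}(2), and $\|e\|_{y_\eps}\lesssim\|e\|_{y'}/(1+s)$ by Lemma \ref{slow}. Diagonalizing the two Hermitian norms simultaneously, we get $\vol E_{y'}\lesssim(1+s)^{-2}\vol E_{y_\eps}$. Letting $s\to\infty$ proves the claim.

It follows that the coefficients of $X$ and $du$ have no common zero in $\overline D$. So there is a field $V_1$ with coefficients in $A^\infty$ such that $du(V_1)=1$ on $Z$. Then $\xi(V_1)=1/g$ on $Z$. By \eqref{xi}, the function $G:=\frac12du\big(d^2X(V_1,V_1)\big)\in A^\infty$ also equals $1/g$ on $Z$. Since $G$ and $X$ have no common zero, there is $G'\in A^\infty$ with $GG'=1$ on $Z$. Put $V_0:=G'V_1$.
\end{proof}

\section{Finite type}

\begin{Proposition}\label{key}
Assume that $D$ has extremal bases near every point of $Z$. Then $Z$ consists of one point $p$, and all eigenvalues of the matrix $A$ in \eqref{Q} have positive real part.
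\end{Proposition}

\begin{proof}
Let $p$ be a point of $Z$ farthest from the origin of $\CC^n$. It is rigid. The entire function $P(y):=\exp\langle y-p,p\rangle$ satisfies $P(p)=1$ and $|P|<1$ on $Z\setminus\{p\}$. We now pass to affine coordinates normalized at $p$, with $\xi_p=dw$. Since $Q$ is a tensor, it has the form \eqref{Q} in these coordinates too, and the spectrum of $A$ is unchanged. For a suitable matrix $M_0$,
$$
X(y_\eps)=-\eps^2(\beta,1)+O(\eps^3),\qquad dX(y_\eps)=i\eps L+\eps^2M_0+O(\eps^3),
$$
where $L:=\begin{pmatrix}A&2\beta\\0&2\end{pmatrix}$.

First we construct a field $V$ with coefficients in $A^\infty$ such that
$$
V(p)=(\beta,1),\qquad dV(p)=-M_0-iI,\qquad\Ree\xi(V)>0\ \text{ on }Z.
$$
The vector $v:=(\beta,1)-V_0(p)$ is annihilated by $\xi_p$. So $\xi(P^Nv)\to0$ uniformly on $Z$ as $N\to\infty$. Fix a large $N$ and put
$$
V(y):=V_0(y)+P(y)^Nv+P(y)^{N'}M(y-p).
$$
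Choose the matrix $M$ so that $dV(p)$ has the required value. This choice does not depend on $N'$. The last term tends to zero uniformly on $Z$ as $N'\to\infty$, so a large $N'$ will do.

Adding to $V$ an affine field of size $O(\eps)$, we obtain $V_\eps$ such that $Y:=i(X+\eps^2V_\eps)$ satisfies
$$
Y(y_\eps)=0,\qquad dY(y_\eps)=-\eps L+\eps^2I .
$$

We claim that the forward trajectories of $Y$ starting near $Z$ remain in $D$ for all time. There is a neighborhood $W$ of $Z$ in $\overline D$ such that, for small $\eps$, the field $iV_\eps$ points strictly inward on $W\cap\partial D$. Then so does $Y$. The maps $\phi_{is}$ fix $Z$ pointwise. So by \eqref{att} there is a neighborhood $W'$ of $Z$ with $\phi_{is}(\overline{W'})\subset W$ for all $s\ge0$. There is also $s_0>0$ with $\phi_{is_0}(\overline D)\subset W'$. For small $\eps$, the flow of $Y$ on the time interval $[0,s_0]$ is uniformly close to that of $iX$. Thus a trajectory of $Y$ starting in $W'\cap D$ stays in $W$, cannot reach $\partial D$, and is again in $W'\cap D$ at time $s_0$. The claim follows by induction.

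So the time-$t$ maps of $Y$, $t\ge0$, are uniformly bounded holomorphic maps on $W'\cap D$ which fix $y_\eps$. By the Cauchy estimates, their differentials $\exp\big(t(-\eps L+\eps^2I)\big)$ at $y_\eps$ are bounded in $t$. Hence every eigenvalue of $L$ has real part at least $\eps$. This proves the assertion about $A$.

Finally, $L$ is the differential of $\partial X/\partial w$ at $p$, and it is invertible. By \eqref{dX}, $p$ is isolated in $Z$. Since $Z$ is connected, $Z=\{p\}$.
\end{proof}

\begin{Proposition}\label{pole}
Assume that $D$ has extremal bases near each point of infinite type. Then $Z$ consists of one point, and this point is of finite type.
\end{Proposition}

\begin{proof}
\emph{Case 1: $D$ has extremal bases near every point of $Z$.} Then $Z=\{p\}$ by Proposition \ref{key}. We return to the coordinates of Section 4 and put $\rho(\eps):=\diam E_{y_\eps}$.

The eigenvalues of $A$ have positive real part. So \eqref{flow} shows that $\Phi_t\to0$ uniformly near $(0,i)$ as $t\to+\infty$. Hence $d\Phi_t(0,i)\to0$. Fix a large $t$ and put
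$$
\vartheta:=1/(1+t^2),\qquad y':=\phi_{t/\eps}(y_\eps).
$$
By \eqref{lim}, $y'-y_{\vartheta\eps}=O(\eps)$ and $\Imm(y'-y_{\vartheta\eps})^w=o(\eps)$. We use Lemma \ref{trans}(2), and then the fact that $\phi_{t/\eps}$ is an isometry. For small $\eps$,
$$
\rho(\vartheta\eps)\lesssim\diam E_{y'}\lesssim|d\Phi_t(0,i)|\,\rho(\eps),
$$
with constants independent of $t$. So for a suitable $t$ we have $\rho(\vartheta\eps)\le\rho(\eps)/2$ for all small $\eps$. Therefore $\rho(\eps)\lesssim\eps^\sigma$ for some $\sigma>0$.

Let $\Gamma$ be a germ of a holomorphic curve at $p$, of multiplicity $k$, with $r\circ\Gamma=O(|\zeta|^{mk})$. If $\eta$ is a small multiple of $\eps^{1/(mk)}$, then $\zeta\mapsto\Gamma(\eta\zeta)+y_\eps$ maps $\DD$ into $D$. By Lemma \ref{slow}, it maps a disc of fixed radius into $E_{y_\eps}$. Thus $\eps^{1/m}\lesssim\eps^\sigma$, that is, $m\le1/\sigma$. So $p$ is of finite type.

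\emph{Case 2: $Z$ contains a point $p$ of finite type.} By assumption this holds whenever Case 1 does not. From (i) and \eqref{triv} we get $\delta^C\lesssim h$ on $D$. With the lower bound for $\kappa_D$ near a point of finite type, this gives a neighborhood $U$ of $p$ and $\sigma>0$ such that
$$
|X|\lesssim h^{1+\sigma}\lesssim\gamma^{-1-\sigma}\quad\text{on }U\cap D.
$$
We may assume that all points of $\overline U\cap\partial D$ are of finite type.

Let $b\in Z\cap U$, and let $y_\eps$ be defined at $b$. By Lemma \ref{rough}, $\gamma(y_\eps)\to\infty$. As long as the curve $s\mapsto\phi_{is}(y_\eps)$ stays in $U$, its length is
$$
\lesssim\int_0^\infty(\gamma(y_\eps)+s)^{-1-\sigma}ds=o(1).
$$
So this curve stays in $U$ and converges to a point at distance $o(1)$ from $b$. By \eqref{att}, any limit map of $\phi_{is}$, as $s\to\infty$, sends $D$ into $\partial D$. Its image contains a point of finite type, so it is constant. Hence the limit of the curve depends on neither $\eps$ nor $b$, and it equals $b$. Thus $Z\cap U=\{p\}$, and $Z=\{p\}$ by connectedness.
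\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi_k(o)\to q\in\partial D$, where $\psi_k\in\Aut(D)$, and assume that $D$ has extremal bases near $q$. We shall show that all boundary points are of finite type. This is the second assertion. It implies the first, since $D$ has extremal bases near any accumulation point of infinite type.

By Cartan's theorem we may assume that $\psi_k\to\pi$ with $\pi(D)\subset\partial D$. If $\pi$ is not constant, then every point of $\pi(D)$ lies on a non-constant analytic disc in $\partial D$. In this case $\pi(D)$ lies in the compact set of points of infinite type, and $H^1(D,\RR)=0$ by assumption. So Proposition \ref{field} applies in either case. By Propositions \ref{smooth} and \ref{pole}, the field $X$ is smooth on $\overline D$ and has exactly one zero $p$, which is of finite type. By \eqref{att}, $\phi_{is}\to p$ uniformly on $\overline D$.

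Let $b\in\partial D$, and let $\Sigma$ be the closure of $\{\phi_t(b):t\in\RR\}$. We claim that $p\in\Sigma$. Suppose not. For $b'\in\Sigma$, the map $\zeta\mapsto\phi_\zeta(b')$ is holomorphic on the upper half-plane, is not constant, and tends to $p$ as $\Imm\zeta\to\infty$. Its image cannot lie in $\partial D$, because the points near $p$ are of finite type. By the maximum principle for $\varrho$, the image lies in $D$.

Hence $\phi_i(\Sigma)$ is a compact subset of $D$, invariant under $\phi_t$ for $t\in\RR$. Take $y\in\phi_i(\Sigma)$. The bounded subharmonic function $\zeta\mapsto\varrho(\phi_\zeta(y))$ is at most $\max_{\phi_i(\Sigma)}\varrho<0$ on $\RR$. So it obeys the same bound on the upper half-plane. This contradicts $\phi_{is}(y)\to p$, and the claim is proved.

Since finite type is an open condition, $\phi_t(b)$ is of finite type for some $t\in\RR$. The map $\phi_t$ is a diffeomorphism of $\overline D$ with holomorphic Taylor series at $b$, so it preserves orders of contact. Hence $b$ is of finite type.
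\end{proof}

\noindent{\bf Remark.} The topological assumption is used only to find the function $\theta$ in Proposition \ref{field}. Extremal bases are used to construct $X$ with the estimate (i), and for the local analysis at $Z$ (Section 4, and Case 1 of Proposition \ref{pole}). Proposition \ref{smooth} needs neither hypothesis, and does not even use pseudoconvexity. By Theorem \ref{main}, a simply connected counterexample to the conjecture must have a point of infinite type near which there are no extremal bases in any holomorphic coordinates.

\end{document}
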